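\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\title[The non $C^1$ set]{The non $C^1$ set of solutions to the special Lagrangian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that viscosity solutions to the special Lagrangian equation with phase zero in $\R^4$, or with any phase in $\R^3$, have continuous gradient outside a countably rectifiable set of codimension one. The codimension is optimal. These solutions also have $BV$ gradient and are analytic almost everywhere. No convexity or semi-convexity is assumed.
\end{abstract}
\maketitle

\section{Introduction}
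If $X$ is a symmetric matrix with eigenvalues $\lambda_i$, we write $F(X) = \sum_i \arctan \lambda_i$. We study continuous viscosity solutions, on a domain $\Omega \subset \R^n$, of the special Lagrangian equation
\begin{equation}\label{sLag}
F(D^2u) = c.
\end{equation}
Harvey and Lawson showed that smooth solutions have area-minimizing gradient graphs \cite{HL1}, and that the Dirichlet problem is well posed in the viscosity sense for every phase $c$ \cite{HL2}.

Viscosity solutions are analytic if $|c| \geq (n-2)\frac{\pi}{2}$ \cite{WaY}, \cite{WY1}, and also if they are convex \cite{CSY}. For the remaining (subcritical) phases the equation is neither convex nor uniformly elliptic, and singularities occur. The first examples were $C^{1,\alpha}$ \cite{NV}, \cite{WY2}. Mooney and Savin \cite{MS} then found a Lipschitz solution in $\R^3$ whose gradient jumps across an analytic surface, and such solutions exist at every subcritical phase \cite{MSh}. More recently, Fan, Li and Wang \cite{FLW} showed that the gradient cannot be estimated by the oscillation. In dimension three, Li and Wei \cite{LW} found the sharp bound on the oscillation under which it can.

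It is natural to ask how large the singularities can be. A semi-convex solution is analytic almost everywhere, by the theorems of Alexandrov and Savin \cite{Sa} (see \cite{F}), and a $C^{1,1}$ solution is analytic off a set of codimension five \cite{BOS}. Both results start from an assumed bound on the Hessian. So does, in effect, the general theory in \cite{ASS}, which requires uniform ellipticity. We show that in low dimensions no such assumption is needed, and that the gradient discontinuity found in \cite{MS} is the largest possible.

For a Lipschitz function $u$, let $\partial u(x)$ be the convex hull of all limits of $\nabla u(y)$ as $y \to x$ through points of differentiability. We say that $\nabla u$ is continuous at $x$ if $\partial u(x)$ is a single point.

\begin{thm}\label{Main}
Let $n = 4$, and let $u \in C(\Omega)$ be a viscosity solution of \eqref{sLag} with $c = 0$. Then $u$ is locally Lipschitz, and the following hold.
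\begin{enumerate}
\item There is a countably $(n-1)$-rectifiable set $J \subset \Omega$ such that $\nabla u$ is continuous at $\Hm^{n-1}$-almost every point of $\Omega \setminus J$. At $\Hm^{n-1}$-almost every $x \in J$, the set $\partial u(x)$ is a segment normal to $J$.
\item $\nabla u \in BV_{loc}(\Omega)$. If $\overline{B_3} \subset \Omega$ and $|\nabla u| \leq L$ in $B_3$, then
$$\int_{J \cap B_1} \operatorname{diam} \partial u \,d\Hm^{n-1} \leq |D^2u|(B_1) \leq C(1+L^2)$$
with $C$ universal.
\item $u$ is analytic outside a relatively closed set of Lebesgue measure zero.
\end{enumerate}
\end{thm}

Phase zero in $\R^4$ contains all subcritical phases in $\R^3$, as one sees by adding a quadratic function of $x_4$. This leads to:

\begin{cor}\label{Three}
The conclusions of Theorem \ref{Main} hold for $n = 3$ and all $|c| < \pi/2$, with $C$ depending on $c$.
\end{cor}

Since solutions in $\R^3$ are analytic for $|c| \geq \pi/2$, this determines the size of the non $C^1$ set for every phase in dimension three. The dimension $n-1$ in (1) cannot be lowered, $BV$ cannot be replaced by $W^{1,1}$ in (2), and the power $L^2$ is optimal.

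Let us describe the proof. Statement (2) comes from a pointwise inequality, $\|D^2v\| \leq 4 - 2\sigma_2(D^2v)$, which survives when the equation is regularized by adding $\epsilon \Delta v$. Its right side can be integrated by parts. The theory of $BV$ functions then provides a set $J$, but it gives only \emph{approximate} limits of $\nabla u$. The main difficulty is to exclude thin steps, that is, layers of tiny measure in which the slope of $u$ is wrong by a definite amount. Since the equation is very degenerate in such layers, the Harnack inequality is not available.

We show instead that the height of a step is, up to a controlled error, subharmonic along some hyperplane. A set of small perimeter is nearly polar for such functions. An iteration then makes the height decay faster than $r^2$ in $B_r$, whereas the equation forces any step to grow at least quadratically. The same barriers prove that $u$ is twice differentiable almost everywhere, which gives (3).

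Several ingredients have precedents. Doubling variables with a concave profile goes back to Ishii and Lions \cite{IL}. It was applied to \eqref{sLag} in $\R^3$ by Li and Wei \cite{LW}, whose argument rests on a convexity of the Hessian transverse to the doubling direction; Lemma \ref{TwoPoint} is a four-dimensional relative of this. The divergence structure of $\sigma_k(D^2u)$ is used for smooth solutions in \cite{WaY}, \cite{WY1}. Riesz kernels are used as barriers for degenerate equations in \cite{HL3}. The passage from twice differentiability to smoothness follows \cite{ASS}, \cite{SY}. Finally, statement (1) is analogous to Silvestre's theorem that entropy solutions of conservation laws are continuous outside the jump set \cite{Si}.

We have not been able to treat the other subcritical cases, namely $n = 4$ with $c \neq 0$, and $n \geq 5$. We also do not bound the Hausdorff dimension of the larger singular set in (3).

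Section \ref{Proof} contains the proof of Theorem \ref{Main}. In Section \ref{Examples} we deduce Corollary \ref{Three}, check the optimality claims, and explain where the method stops.

\section{Proof of Theorem \ref{Main}}\label{Proof}
Throughout this section we work in $\R^4$, and $e$ denotes a unit vector. For a symmetric matrix $X$ we write $\|X\|$ for the operator norm, $X(\xi) = \xi \cdot X\xi$, and $X|_T$ for the restriction of this form to a subspace $T$. We let $M(X)$ be the sum of the three largest eigenvalues of $X$. Equivalently,
$$M(X) = \max \{\tr (X|_T) : \dim T = 3\},$$
so $M$ is subadditive. Along with $u$ we consider viscosity solutions of
\begin{equation}\label{Reg}
F(D^2v) + \epsilon \Delta v = 0, \qquad 0 \leq \epsilon \leq 1.
\end{equation}
This equation is preserved by $v \mapsto -v$ and by adding affine functions.

\vspace{3mm}

{\bf Step 1: A two-point maximum principle.} We begin with two facts about matrices.

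\begin{lem}\label{RankOne}
Assume that $Se = 0$ and $\nu \cdot e = 1$, and let $T = \nu^{\perp}$. Then for $|t| \geq 2$,
$$\left|F(S + t\,\nu \otimes \nu) - F(S|_T) - \frac{\pi}{2}\operatorname{sign} t\right| \leq \frac{2}{|t|}.$$
\end{lem}

\begin{proof}
By symmetry we may take $t \geq 2$. With $z = \nu \cdot (I+iS)^{-1}\nu$ we have
$$\det(I + i(S + t\,\nu \otimes \nu)) = itz\left(1 + \frac{1}{itz}\right)\det(I+iS).$$
Since $e$ is in the kernel of $S$,
$$\operatorname{Re} z = \nu \cdot (I+S^2)^{-1}\nu \geq (\nu \cdot e)^2 = 1.$$
As $F(S + t\,\nu \otimes \nu)$ is a continuous argument of the determinant, it differs from the principal argument of $1 + (itz)^{-1}$ by a constant on $[2,\infty)$. When $t \to \infty$, one eigenvalue tends to $+\infty$ and the others tend to those of $S|_T$. The constant is therefore $F(S|_T) + \pi/2$. The principal argument has size at most $\arcsin(1/t) \leq 2/t$.
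\end{proof}

\begin{lem}\label{Trace}
Let $A, B$ be symmetric $3 \times 3$ matrices, and let $\eta > 0$ satisfy $\eta(2 + \|B\|) \leq 1/100$. If $F(A)$ and $F(B-A)$ are both at least $\pi/2 - \eta$, then $\tr B > 0$.
\end{lem}

\begin{proof}
Let $N$ be either $A$ or $B-A$, with eigenvalues $\lambda_1 \geq \lambda_2 \geq \lambda_3$, and let $\theta_i = \arctan \lambda_i$. It suffices to show that $\tr N > 0$. We have $\theta_2 + \theta_3 > -\eta$, so $\lambda_2 > -1$. The same is true of $B - N$, and hence $\lambda_2 < 1 + \|B\|$. Thus $\eta(1 + |\lambda_2|) \leq 1/100$, and
$$-\lambda_3 < \tan(\theta_2 + \eta) = \lambda_2 + \frac{(1+\lambda_2^2)\tan \eta}{1 - \lambda_2\tan\eta} \leq \lambda_2 + \frac{1 + |\lambda_2|}{50}.$$
On the other hand $3\theta_1 \geq \pi/2 - \eta$, so $\lambda_1 \geq 1/2$ and $1 + |\lambda_2| \leq 4\lambda_1$. It follows that $\tr N > 0$.
\end{proof}

The next lemma says that the height of a step must grow quadratically, and that it is nearly subharmonic along some hyperplane.

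\begin{lem}\label{TwoPoint}
Let $v$ solve \eqref{Reg}, let $\varphi$ be $C^2$, and let $\sigma \in \R$ and $K \geq 10^4$. Assume that
\begin{equation}\label{W}
W(x,t) = v(x+te) - v(x) - \sigma t + Kt^2 - \varphi(x)
\end{equation}
has an interior local maximum at $(x_0,t_0)$. Then
\begin{enumerate}
\item[(a)] $\|D^2\varphi(x_0)\| \geq 1/4$;
\item[(b)] if $\epsilon = 0$, then $M(D^2\varphi(x_0)) \geq -10^5K^{-1}\|D^2\varphi(x_0)\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi = D^2\varphi(x_0) + \delta I$ with $\delta > 0$ small. We claim that there are symmetric matrices $X, Y$ with
\begin{equation}\label{Signs}
F(X) + \epsilon \tr X \geq 0 \geq F(Y) + \epsilon \tr Y
\end{equation}
and
\begin{equation}\label{Sums}
X(\xi + se) + Ks^2 \leq Y(\xi) + \Phi(\xi) \quad \text{for all } \xi \in \R^4, \ s \in \R.
\end{equation}
To see this, make the maximum strict by subtracting a quartic. Replace $x + te$ by a free variable $y$ and $t$ by $(y-x) \cdot e$, and subtract $N|\Pi(y-x)|^2$, where $\Pi$ is the projection onto $e^{\perp}$. For $N$ large the resulting function has a local maximum near $(x,y) = (x_0, x_0 + t_0e)$. The theorem of sums \cite[Theorem 3.2]{CIL} gives $X, Y$ satisfying \eqref{Signs}, such that $\operatorname{diag}(X,-Y)$ is bounded above by the Hessian of the test function, up to an error as small as we like. On the vector $(\xi + se, \xi)$ this Hessian equals $D^2\varphi(\xi) - 2Ks^2$ up to another small error, because the penalty term does not contribute. Both errors are absorbed by $\delta|\xi|^2 + Ks^2$.

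Taking $\xi = 0$ in \eqref{Sums} shows that $k := -X(e) \geq K$. Let
$$\nu = Xe/X(e), \qquad T = \nu^{\perp}, \qquad A = X|_T.$$
Then $\nu \cdot e = 1$, and $X + k\,\nu \otimes \nu$ has $e$ in its kernel. By Lemma \ref{RankOne},
\begin{equation}\label{Top}
F(X) \leq F(A) - \pi/2 + 2/K.
\end{equation}
Assume for now that $\|\Phi\| \leq K/4$. Write $\xi = \zeta + ae$ with $\zeta \in T$ and $a = \nu \cdot \xi$, and take $s = -a$ in \eqref{Sums}. Since
$$\Phi(\xi) \leq \Phi(\zeta) + 4K^{-1}\|\Phi\|^2|\zeta|^2 + (K/4 + \|\Phi\|)a^2,$$
we obtain
$$Y(\xi) \geq (A-B)(\zeta) + \frac{K}{2}(\nu \cdot \xi)^2, \qquad B := \Phi|_T + 4K^{-1}\|\Phi\|^2 I.$$
The form $\xi \mapsto (A-B)(\zeta)$ has $e$ in its kernel, so Lemma \ref{RankOne} gives
\begin{equation}\label{Bottom}
F(Y) \geq F(A-B) + \pi/2 - 4/K.
\end{equation}

If (a) fails, then $\|\Phi\| \leq 1/4$ for $\delta$ small, and \eqref{Top}, \eqref{Bottom} imply that
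$$F(Y) - F(X) \geq \pi - 6/K - 3\|B\| > 2.$$
However, $X \leq Y + \Phi$ by \eqref{Sums}, so \eqref{Signs} gives $F(Y) - F(X) \leq \epsilon \tr \Phi \leq 1$. This proves (a).

If (b) fails, then $M(\Phi) < -10^5K^{-1}\|\Phi\|^2$ for $\delta$ small. Since $M(\Phi) \geq -3\|\Phi\|$, this forces $\|\Phi\| \leq 10^{-4}K$, and thus $\|B\| \leq 2 \cdot 10^{-4}K$. By \eqref{Signs}, \eqref{Top} and \eqref{Bottom}, Lemma \ref{Trace} applies with $\eta = 4/K$. Hence
$$0 < \tr B \leq M(\Phi) + 12K^{-1}\|\Phi\|^2 < 0,$$
a contradiction.
\end{proof}

\begin{lem}\label{Lip}
Let $v$ solve \eqref{Reg} near $\overline{B_{2r}(x_1)}$, and let $0 < \tau \leq r/300$. If $v(x+te) - v(x) \leq r^2/10$ for $x \in \overline{B_r(x_1)}$ and $0 \leq t \leq \tau$, then
$$v(x_1 + te) - v(x_1) \leq r^2t/\tau \quad \text{for } 0 \leq t \leq \tau.$$
\end{lem}

\begin{proof}
Let $h = r^2/10$. In \eqref{W} take $\sigma = 4h/\tau$, $K = 2h/\tau^2 \geq 10^4$ and $\varphi = |x-x_1|^2/10$. Then $W \leq 0$ on the boundary of $\overline{B_r(x_1)} \times [0,\tau]$. By Lemma \ref{TwoPoint}(a), $W$ has no interior maximum. Hence $W(x_1,\cdot) \leq 0$.
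\end{proof}

Since $u$ is locally uniformly continuous, Lemma \ref{Lip} with $\tau$ small shows that $u$ is locally Lipschitz.

\vspace{3mm}

{\bf Step 2: The $BV$ estimate.} Let $\sigma_k$ be the $k$-th elementary symmetric function of the eigenvalues.

\begin{lem}\label{Sigma}
Let $X$ be a symmetric $4 \times 4$ matrix.
\begin{enumerate}
\item[(a)] If $F(X) + \epsilon \tr X = 0$ for some $\epsilon > 0$, then $\|X\| \leq 4 - 2\sigma_2(X)$.
\item[(b)] If $F(X) \geq 0$, then $M(X) \geq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first a matrix $X'$ with $F(X') = 0$, and order its angles so that $|\theta_1| \geq \dots \geq |\theta_4|$. Then $\det(I + iX') = 1 - \sigma_2 + \sigma_4$ is equal to $V = \prod \sec \theta_i$, and $\sigma_4 = V\prod \sin\theta_i$. Therefore
$$1 - \sigma_2(X') \geq V(1 - |\sin \theta_4|) \geq \tfrac12 V\cos^2\theta_4 \geq \tfrac12 \sec\theta_1 \geq \tfrac12\|X'\|.$$
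In (a) we may assume, replacing $X$ by $-X$ if necessary, that $\tr X \geq 0 \geq F(X)$. Choose $t \geq 0$ such that $X' = X + tI$ has $F(X') = 0$. Since $\sigma_2(X') = \sigma_2(X) + 3t \tr X + 6t^2$, we get
$$\sigma_2(X) \leq 1 - \tfrac12(\|X\| - t) - 6t^2 \leq 2 - \tfrac12\|X\|.$$

For (b), order the angles as $\theta_1 \geq \dots \geq \theta_4$. We may assume that $\theta_3 < 0$, and then $\theta_1 + \theta_2 \geq 2|\theta_3|$. If $\theta_2 \geq 0$, the convexity of $\tan$ on $[0,\pi/2)$ gives $\lambda_1 + \lambda_2 \geq 2|\lambda_3|$. If $\theta_2 < 0$, its superadditivity gives $\lambda_1 \geq |\lambda_2| + |\lambda_3|$.
\end{proof}

Assume now that $\overline{B_3} \subset \Omega$ and $|\nabla u| \leq L$ in $B_3$. For $\epsilon \in (0,1]$ equation \eqref{Reg} is uniformly elliptic, and Perron's method \cite{CIL} gives a solution $v_{\epsilon} \in C(\overline{B_3})$ that agrees with $u$ on $\partial B_3$. Here one can use the affine barriers
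$$u(z) \pm \left(\delta + C_{\delta}(9 - x \cdot z)\right), \qquad z \in \partial B_3,$$
which do not depend on $\epsilon$. As $\epsilon \to 0$, the upper and lower relaxed limits of $v_{\epsilon}$ are thus a sub- and a super-solution of \eqref{sLag} with boundary values $u$. By the comparison principle \cite{HL2} both are equal to $u$, so $v_{\epsilon} \to u$ uniformly. For $\epsilon$ small we can then apply Lemma \ref{Lip} with $r = 1/4$ and $\tau = (1200(1+L))^{-1}$, and conclude that
$$|\nabla v_{\epsilon}| \leq 75(1+L) \quad \text{in } B_2.$$

Because $F$ is bounded, $|\Delta v_{\epsilon}| \leq 2\pi/\epsilon$ in the viscosity sense, and hence in the sense of distributions. It follows that $v = v_{\epsilon}$ lies in $W^{2,p}_{loc}$ for all $p < \infty$. In particular $v$ is twice differentiable, and satisfies \eqref{Reg} pointwise, almost everywhere. Take $0 \leq \chi \in C^{\infty}_c(B_2)$ with $\chi = 1$ in $B_1$. Lemma \ref{Sigma}(a) and two integrations by parts give
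\begin{align*}
\int \chi\|D^2v\| &\leq 4\int \chi - 2\int \chi\,\sigma_2(D^2v) \\
&= 4\int\chi + \int \left(\Delta\chi\,|\nabla v|^2 - D^2\chi(\nabla v)\right) \leq C(1+L^2).
\end{align*}
Letting $\epsilon \to 0$ we obtain $|D^2u|(B_1) \leq C(1+L^2)$. By translation and the scaling $u(\rho x)/\rho^2$, we also get $\nabla u \in BV_{loc}(\Omega)$.

\vspace{3mm}

{\bf Step 3: Barriers.} We now build functions that are small everywhere, but strictly superharmonic on every hyperplane near a set of small perimeter.

\begin{lem}\label{Barrier}
For each $\theta \in (0,1/2]$ there are $\omega_0, C > 0$ with the following property. Let $0 < s \leq r$, and let $A$ be a measurable set with
$$\omega := r^{-4}|A \cap B_{2r}| + r^{-3}\Per(A, B_{2r}) \leq \omega_0.$$
Let $E \subset \overline{B_r}$, and assume that for each $x \in E$ there is $\rho \in [s,r]$ such that $|A \cap B_{\rho}(x)| \geq \theta|B_{\rho}|$. Then there is $\psi \in C^{\infty}(\R^4)$ with
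$$0 \leq \psi \leq C\omega^{2/3}r^2, \qquad \|D^2\psi\| \leq C\log(2r/s), \qquad M(D^2\psi) \leq -1 \text{ on } E.$$
\end{lem}

\begin{proof}
For $x \in E$ and $\omega_0$ small, the density of $A$ in $B_r(x)$ is less than $\theta$. By continuity it equals $\theta$ in some ball $B_{\rho}(x)$ with $\rho \in [s,r]$. The relative isoperimetric inequality gives $\rho^3 \leq C\Per(A, B_{\rho}(x))$ for this ball. By the Vitali covering lemma, $E$ is therefore covered by finitely many dyadic cubes $Q_i$, with centers $x_i$ and sides $\ell_i \geq s$, such that
$$m := \sum \ell_i^3 \leq C\omega r^3 \leq r^3.$$
Only finitely many cubes can appear in such covers, if we discard those that miss $E$. We may thus choose a cover for which $m$ is least. Then for every dyadic cube $Q$, of side $\ell$,
$$\sum_{Q_i \subset Q} \ell_i^3 \leq \ell^3,$$
since otherwise we could replace these cubes by $Q$.

Let $d_i(x) = (\ell_i^2 + |x-x_i|^2)^{1/2}$ and
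$$\psi = 2\sum_i \ell_i^3/d_i.$$
For any hyperplane $T$,
$$\tr \left(D^2d_i^{-1}|_T\right) \leq -3d_i^{-3} + 3|x-x_i|^2d_i^{-5} = -3\ell_i^2d_i^{-5}.$$
So each term in $\psi$ has $M \leq 0$. On $Q_i$ we have $d_i \leq \sqrt{2}\,\ell_i$, and there the $i$-th term has $M \leq -6 \cdot 2^{-5/2} < -1$. This gives the last inequality.

For the other two, fix $x$ and let $N(\rho)$ be the sum of $\ell_i^3$ over the indices with $d_i(x) \leq \rho$. The corresponding cubes lie in a bounded number of dyadic cubes with side in $[\rho, 2\rho)$. Hence $N(\rho) \leq \min\{C\rho^3, m\}$, and $N(\rho) = 0$ for $\rho < s$. We conclude that
$$\psi(x) = 2\int_0^{\infty}\frac{N(\rho)}{\rho^2}\,d\rho \leq Cm^{2/3}, \qquad \|D^2\psi(x)\| \leq C\int_s^{\infty}\frac{N(\rho)}{\rho^4}\,d\rho \leq C\log\frac{2r}{s}. \qedhere$$
\end{proof}

{\bf Step 4: Continuity of the gradient.} The following lemma is the heart of the proof. It turns approximate bounds on a directional derivative into true ones.

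\begin{lem}\label{NoSteps}
Assume that $0 \in \Omega$, and that the set $A = \{u_e > \lambda\}$ satisfies
$$|A \cap B_r| = o(r^4), \qquad \Per(A, B_r) = o(r^3) \qquad \text{as } r \to 0.$$
Then $p \cdot e \leq \lambda$ for all $p \in \partial u(0)$.
\end{lem}

\begin{proof}
Subtracting a linear function, we may assume that $\lambda = 0$. Fix $\delta > 0$, and let $L \geq \delta$ be a Lipschitz constant for $u$ near $0$. Below, $C$ depends only on $\delta$ and $L$.

We first observe that there is $\theta = \theta(\delta/L) \in (0,1/2]$ such that, for $x$ near $0$ and $t > 0$ small,
\begin{equation}\label{Density}
u(x+te) - u(x) \geq \delta t \quad \Longrightarrow \quad |A \cap B_{2t}(x)| \geq \theta|B_{2t}|.
\end{equation}
Indeed, $u(x'+te) - u(x') \geq \delta t/2$ for all $x' \in B_{\delta t/(4L)}(x)$. For almost every such $x'$, a fraction at least $\delta/(2L)$ of the segment from $x'$ to $x' + te$ lies in $A$. Now integrate in $x'$.

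Let $\kappa > 0$ be small depending on $\delta$ and $L$, and then let $r_0$ be small. Define
$$r_j = 2^{-j}r_0, \qquad H_j = 8^{-j}\kappa r_0, \qquad \beta_j = (2 - 2^{-j})\delta.$$
We claim that for all $j \geq 0$,
\begin{equation}\label{Induction}
u(x+te) - u(x) \leq \beta_jt + H_j \quad \text{for } x \in \overline{B_{r_j}}, \ 0 \leq t \leq r_j.
\end{equation}
If this fails for $j = 0$, then $t \geq \kappa r_0/L$, and \eqref{Density} shows that $A$ occupies a fraction of $B_{3r_0}$ that is bounded below independently of $r_0$. For $r_0$ small this is impossible.

Assume that \eqref{Induction} holds for some $j$. Write $r = r_j$, $H = H_j$, and let
$$\delta_j = \beta_{j+1} - \beta_j = 2^{-j-1}\delta, \qquad \tau = \frac{4H}{\delta_j}, \qquad K = \frac{\delta_j^2}{8H}, \qquad \Lambda = \frac{4H}{r^2}.$$
We have $\tau \leq r/2$ if $\kappa \leq \delta/16$, and $K \geq 10^4$ if $r_0$ is small, in both cases for all $j$. Fix $x_1 \in \overline{B_{r/2}}$ and a smooth function $\varphi \geq \Lambda|x-x_1|^2$, and consider the function $W$ in \eqref{W} with $v = u$ and $\sigma = \beta_{j+1}$. Since $K\tau = \delta_j/2$, on $\overline{B_r} \times [0,\tau]$ we have
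\begin{equation}\label{WBound}
W(x,t) \leq \left[u(x+te) - u(x) - \beta_jt\right] - \frac{\delta_j}{2}t - \varphi(x).
\end{equation}
The bracket vanishes when $t = 0$, and it is at most $H$. Moreover $\delta_j\tau/2 = 2H$, and $\varphi \geq H$ on $\partial B_r$. Thus $W \leq 0$ on the boundary of $\overline{B_r} \times [0,\tau]$.

Let $E$ be the set of $x \in \overline{B_r}$ at which the bracket is at least $H/16$ for some $t \in [0,\tau]$. Any such $t$ is at least $H/(16L)$. By \eqref{Density}, Lemma \ref{Barrier} applies with $s = H/(8L)$, and $\omega$ is as small as we like if $r_0$ is small. With the resulting function $\psi$, take
$$\varphi = \frac{H}{16} + \Lambda|x-x_1|^2 + 12\Lambda\psi.$$
Suppose that $W$ has a positive maximum, at $(x_0,t_0)$. This is an interior point, and $x_0 \in E$ by \eqref{WBound}. Therefore
$$M(D^2\varphi(x_0)) \leq 6\Lambda - 12\Lambda = -6\Lambda, \qquad \|D^2\varphi(x_0)\| \leq C\Lambda\log(16Lr/H).$$
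Using Lemma \ref{TwoPoint}(b) and $H/r = 4^{-j}\kappa$, we get
$$1 \leq C\frac{\Lambda}{K}\log^2\frac{16Lr}{H} \leq C\kappa^24^{-j}\log^2\frac{16L4^j}{\kappa}.$$
If $\kappa$ is small, this is false for every $j \geq 0$. Hence $W \leq 0$, and for $0 \leq t \leq \tau$,
$$u(x_1+te) - u(x_1) - \beta_{j+1}t \leq \varphi(x_1) \leq \frac{H}{16} + C\omega^{2/3}H \leq \frac{H}{8},$$
provided $r_0$ is small. For $\tau \leq t \leq r$ the left side is at most $H - \delta_j\tau < 0$. This proves \eqref{Induction} for $j+1$.

To finish, note that $\Lambda = 4\kappa 2^{-j}/r_0$. Fix $j$ so large that $2\Lambda < 1/4$, and now take $\varphi = \Lambda|x-x_1|^2$. As before, $W \leq 0$ on the boundary, and this time Lemma \ref{TwoPoint}(a) excludes an interior maximum. Since $\varphi(x_1) = 0$, we obtain
$$u(x_1+te) - u(x_1) \leq 2\delta t \quad \text{for all } x_1 \in \overline{B_{r_j/2}}, \ 0 \leq t \leq \tau.$$
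Thus $u_e \leq 2\delta$ near the origin. As $\delta$ was arbitrary, the lemma follows.
\end{proof}

We can now prove (1). We use the following facts about the $BV$ map $\nabla u$, all of which can be found in \cite[Chapters 2 and 3]{AFP}. Its approximate jump set $J$ is countably $3$-rectifiable. At $x \in J$ it has approximate limits $p^{\pm}(x)$ from the two sides of the hyperplane normal to a unit vector $\nu(x)$, and
$$D^2u \llcorner J = (p^+ - p^-) \otimes \nu \ \Hm^3 \llcorner J.$$
Since $D^2u$ is symmetric, $p^+ - p^-$ is parallel to $\nu$ at $\Hm^3$-almost every point of $J$. At $\Hm^3$-almost every $x \notin J$ there is a single approximate limit, which we denote by both $p^+(x)$ and $p^-(x)$. For each $e$, the set $\{u_e > \lambda\}$ has locally finite perimeter for almost every $\lambda$. Finally, if $A$ has locally finite perimeter, then $\Per(A, B_r(x)) = o(r^3)$ at $\Hm^3$-almost every point $x$ where $A$ has density zero. (Such points lie off the reduced boundary, which carries the perimeter measure.)

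Fix a countable dense set of directions $e$, and for each of them a countable dense set of levels $\lambda$ of finite perimeter. If $\lambda > \max\{p^+(x) \cdot e,\, p^-(x) \cdot e\}$, then $\{u_e > \lambda\}$ has density zero at $x$. So for $x$ outside a single $\Hm^3$-null set, Lemma \ref{NoSteps} applies at $x$ to all these pairs $(e,\lambda)$. Hence
$$p \cdot e \leq \max\{p^+(x) \cdot e,\, p^-(x) \cdot e\} \quad \text{for all } p \in \partial u(x) \text{ and all } e.$$
This says that $\partial u(x)$ is contained in the segment $[p^-(x), p^+(x)]$. Since it is convex and contains the endpoints, it is equal to the segment. This proves (1). Together with the formula for $D^2u \llcorner J$ and Step 2, it also completes the proof of (2).

\vspace{3mm}

{\bf Step 5: Analyticity almost everywhere.} A $BV$ map is differentiable in the $L^1$ sense almost everywhere, with differential given by the absolutely continuous part of its derivative \cite[Theorem 3.83]{AFP}. So at almost every point, which we take to be the origin, there is a quadratic polynomial $q$ such that $w = u - q$ satisfies $w(0) = 0$ and $\int_{B_r}|\nabla w| = o(r^5)$. Integrating along rays, we also get $\int_{B_r}|w| = o(r^6)$. We claim that
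\begin{equation}\label{Twice}
w(x) = o(|x|^2).
\end{equation}

Let $m(r) = r^{-2}\max_{\overline{B_r}} w^+$, and fix $\eta > 0$. By the coarea formula, for each small $r$ there is $\lambda \in (\eta r^2/2, \eta r^2)$ such that $A = \{w > \lambda\}$ satisfies
$$\Per(A, B_{2r}) \leq \frac{2}{\eta r^2}\int_{B_{2r}}|\nabla w| = o(r^3), \qquad |A \cap B_{2r}| \leq \frac{2}{\eta r^2}\int_{B_{2r}}|w| = o(r^4).$$
The compact set $E = \{w \geq \eta r^2\} \cap \overline{B_r}$ lies in the open set $A$. So Lemma \ref{Barrier} applies with $\theta = 1/2$ and some $s > 0$. It gives a function $\psi$ with $0 \leq \psi \leq o(r^2)$ and $M(D^2\psi) \leq -1$ on $E$. For $x_1 \in \overline{B_{r/2}}$ let
$$\varphi = q + \eta r^2 + 4m(r)|x-x_1|^2 + \left(1 + 3\|D^2q\| + 24m(r)\right)\psi.$$
Then $u \leq \varphi$ on $\partial B_r$ and on $B_r \setminus E$. On $E$ we have $M(D^2\varphi) \leq -1$, and thus $F(D^2\varphi) < 0$ by Lemma \ref{Sigma}(b). Since $u$ is a sub-solution, $u - \varphi$ cannot have a positive maximum. Evaluating at $x_1$ we find that
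$$m(r/2) \leq 4\eta + o(1)\left(1 + \|D^2q\| + m(r)\right) \leq 5\eta + \tfrac12 m(r)$$
for all small $r$. Iterating, we get $\limsup_{r \to 0} m(r) \leq 10\eta$. Since $\eta$ is arbitrary and the same argument applies to $-u$, this proves \eqref{Twice}.

By \eqref{Twice}, $F(D^2q) = 0$, and the functions $w(rx)/r^2$ tend to zero uniformly in $B_1$. They solve the equation $F(D^2q + D^2\,\cdot\,) = 0$, which is smooth, elliptic, and uniformly elliptic near the zero matrix. Savin's theorem \cite{Sa} states that sufficiently small viscosity solutions of such an equation in $B_1$ are $C^{2,\alpha}$ in $B_{1/2}$. Hence $u$ is $C^{2,\alpha}$, and therefore analytic, near the origin. The open set on which $u$ is analytic thus has full measure. This completes the proof of Theorem \ref{Main}.

\section{Dimension Three and Related Examples}\label{Examples}
Let $u$ solve \eqref{sLag} in a domain of $\R^3$, with $|c| < \pi/2$. Then
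$$U(x,x_4) = u(x) - \frac{\tan c}{2}\,x_4^2$$
is a viscosity solution with phase zero in $\R^4$. Indeed, if $\varphi$ touches $U$ from above at a point, let $N = D^2\varphi + (\tan c)\,e_4 \otimes e_4 + \delta I$ there, with $\delta > 0$. Then $N_{44} > 0$. Minimizing the form $N$ in the last variable gives a $3 \times 3$ matrix $S$ with $N \geq \operatorname{diag}(S,0)$, and $S$ is the Hessian of a quadratic polynomial touching $u$ from above. Hence $F(D^2\varphi + \delta I) \geq F(S) - c \geq 0$, and we let $\delta \to 0$. The super-solution property is checked in the same way.

\begin{proof}[Proof of Corollary \ref{Three}]
The Lipschitz regularity, the $BV$ estimate and statement (3) pass directly from $U$ to $u$. Suppose that $A = \{u_e > \lambda\} \subset \R^3$ satisfies $|A \cap B_r(x)| = o(r^3)$ and $\Per(A, B_r(x)) = o(r^2)$. Then $A \times \R$ satisfies the hypotheses of Lemma \ref{NoSteps} for $U$ at $(x,0)$, in the direction $(e,0)$. So that lemma holds in $\R^3$, and the argument which follows it applies with $\Hm^2$ in place of $\Hm^3$.
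\end{proof}

The solution constructed in \cite[Theorem 1.1]{MS} has phase $c \in [0,\pi/2)$, and its gradient jumps across an analytic surface. For this solution $J$ has positive $\Hm^2$ measure, and $\nabla u \notin W^{1,1}_{loc}$. The corresponding function $U$ has the same properties in $\R^4$, with $\Hm^3$ in place of $\Hm^2$. Hence neither the dimension in (1) nor the space $BV$ in (2) can be improved.

For the constant in (2), consider the entire solutions with phase zero
$$u_k = \tfrac12(x_1^2 - x_2^2)\cos(2kx_3) - x_1x_2\sin(2kx_3)$$
from \cite{FLW}, as recorded in \cite{LW}. Their Lipschitz constants in $B_3$ are of order $k$. Since $\partial_{33}u_k = -4k^2u_k$, the mass $|D^2u_k|(B_1)$ is of order $k^2$. Thus the power $L^2$ is optimal, and the $BV$ norm of the gradient is not controlled by the oscillation of the solution.

\begin{rem}
The cases treated here are exactly the subcritical ones in which $\sigma_2$ is bounded above on the level set $\{F = c\}$. Indeed, by symmetry we may assume that $0 \leq c < (n-2)\frac{\pi}{2}$. If $n \geq 5$, or if $n = 4$ and $c > 0$, then $|c - \pi| < (n-2)\frac{\pi}{2}$. The level set then contains matrices with two eigenvalues equal to $t \to \infty$ and all the others bounded, and along these $\sigma_2 \to \infty$. So Step 2 fails in these cases, and we do not know whether the conclusions of Theorem \ref{Main} remain true.
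\end{rem}

\end{document}
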